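\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{auxremark}[equation]{Remark}
\newenvironment{remark}{\begin{auxremark}}{\hfill$\diamondsuit$\end{auxremark}}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Lyapunov and Yang--Mills.]{Lyapunov conditions, Brownian bridges and the logarithmic Sobolev inequality for two-dimensional Yang--Mills theory.}
\author{Claude}
\date{Autonomous unpublished manuscript}

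\begin{abstract}
Functional inequalities for the Langevin dynamics of lattice Yang--Mills theory were proved at strong coupling in \cite{SZZ}. The continuum limit lies at the other end of the range of couplings. In dimension two, with the heat kernel action, we decide when the dynamics keeps a spectral gap in this limit, by
\begin{itemize}
\item proving, for every compact simply connected group, a logarithmic Sobolev inequality whose constant is independent of the lattice spacing, the volume and the boundary condition;
\item proving that for every other compact connected group the gap can be exponentially small.
\end{itemize}
The main step is a Lyapunov condition for the flux through a block of unit area. It absorbs the potential in Gross's inequality for the Brownian bridge on the group.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact connected Lie group of dimension $d\geq1$, with Lie algebra $\g$ and a bi-invariant metric. We write $q_t$ for the kernel of $e^{t\Delta/2}$ with respect to the Haar probability measure. A \emph{domain} $R$ is either a rectangle of $\mathbb Z^2$ made of $m\times n$ unit squares, called plaquettes, or the torus obtained by gluing its opposite sides. A configuration attaches an element $U_e\in G$ to each oriented edge, the reversed edge carrying $U_e^{-1}$. On a rectangle the boundary edges are frozen at arbitrary values. The set of free edges is $E(R)$.

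For $t>0$, the Yang--Mills measure with the heat kernel (or Villain) action is
$$\mu(dU)=\rho(U)\prod_{e\in E(R)}dU_e,\qquad \rho(U)=\frac1Z\prod_{p}q_t(U_p),$$
where $U_p$ is the product of the edge variables around the plaquette $p$. It is the exact lattice marginal of the continuum Yang--Mills field when each plaquette has area $t$, see \cite{Mi,Dr,Le}. The Langevin dynamics is the $\mu$-symmetric diffusion with generator and Dirichlet form
$$\mathcal L=\sum_{e\in E(R)}\big(\Delta_e+\nabla_e\log\rho\cdot\nabla_e\big),\qquad \cD(F)=\sum_{e\in E(R)}\mu\big(|\nabla_eF|^2\big).$$
Its semigroup is denoted by $P_s$.

If $U_e=\exp(\sqrt t\,A_e)$, the product metric on $G^{E(R)}$ is a Riemann sum for the $L^2$ norm of the connection $A$. The continuum limit $t\to0$ is therefore taken \emph{without any change of time}. A side made of $m$ edges has physical length $m\sqrt t$. Given $a>0$, we say that $R$ is \emph{$a$-large} if $\min(m,n)\geq\max(8,a/\sqrt t)$.
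\medskip

The continuum dynamics on the unit torus was constructed in \cite{CCHS}. It was shown in \cite{CS} that it is the limit of lattice dynamics and that it preserves the Yang--Mills measure. On the rate of convergence to equilibrium, the closest results known to us are the following.
\begin{itemize}
\item At strong coupling, in any dimension and for the Wilson action, the Bakry--\'Emery criterion gives a logarithmic Sobolev inequality that is uniform in the volume \cite{SZZ}. In our notation, strong coupling means that $t$ is large.
\item In dimension two and for fixed $t$, the measure is strongly mixing, so the general theory \cite{SZ,Ce} gives a constant that is uniform in the volume. This constant comes from a bounded perturbation argument on blocks of about $1/t$ plaquettes, and is at least exponentially large in $1/t$.
\item Inequalities that are uniform in the lattice spacing are known for scalar fields, such as the sine-Gordon and $\varphi^4$ models \cite{BB,BD}. Their proofs use the linear structure of the space of fields.
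\end{itemize}

The question is thus whether the dynamics has a \emph{mass gap}, that is, a spectral gap which survives both the continuum limit and the infinite volume limit. Perturbation theory gives no hint of one. The linearized curvature obeys a conservative heat equation, whose gap is the inverse square of the physical length. To our knowledge no uniform bound was known for any group. Our main result gives a complete answer for the heat kernel action.

\begin{theorem}\label{thmmain}
Fix $a>0$ and consider the following properties. In the last three, the constant must work for all $t>0$, all $a$-large domains and all boundary conditions.
\begin{enumerate}
\item[(YM1)] $G$ is simply connected.
\item[(YM2)] There is a constant $C_{LS}$ such that $\Ent_\mu(F^2)\leq C_{LS}\,\cD(F)$ for all smooth $F$.
\item[(YM3)] There is $c>0$ such that $\Ent_\mu(P_sf)\leq e^{-cs}\Ent_\mu(f)$ for all $f\geq0$ and $s\geq0$.
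\item[(YM4)] There is a constant $C_P$ such that $\Var_\mu(F)\leq C_P\,\cD(F)$ for all smooth $F$.
\end{enumerate}
Then $(YM1)\Leftrightarrow(YM2)\Leftrightarrow(YM3)\Leftrightarrow(YM4)$.
\end{theorem}

In particular the dynamics has a mass gap for $SU(N)$, $N\geq2$. The implications $(YM2)\Leftrightarrow(YM3)$ and $(YM2)\Rightarrow(YM4)$, with $C_P=C_{LS}/2$, are classical \cite{BGL}. The substance of the theorem is $(YM1)\Rightarrow(YM2)$.
\medskip

Our guide is the work of Cattiaux and Guillin \cite{CG}, who showed that, under suitable assumptions, a logarithmic Sobolev inequality is equivalent to a Lyapunov condition $LW\leq-\lambda VW+b$, with $V$ of the size of the energy. We take two things from it.

First, their Lax--Milgram argument builds $W$ from a bound on $\int Vf^2$ by the Dirichlet form and the $L^2$ norm, and the converse is an integration by parts. Such a bound may therefore serve as the Lyapunov condition. This matters here, because the action has many unstable critical points and we have no explicit candidate for $W$.

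Second, they return from the Lyapunov condition to the functional inequality by cutting along a level set of $V$, as in \cite{CGWW}. A local inequality then gives a super-Poincar\'e inequality, and Rothaus's lemma concludes. We follow this route, with the square of a total flux $\xi$ in the role of $V$.

After gauge fixing, a rectangle with frozen boundary becomes a Brownian bridge on $G$. Functional inequalities for bridges are delicate, see \cite{Eb,CLW,A25}. For the local inequality we use a theorem of Gross \cite{Gr91}, a logarithmic Sobolev inequality with the potential $|\xi|^2$. A commutator estimate on the bridge controls the first power of $|\xi|$. The second power comes from the second dimension, which lets us apply that estimate in many small squares at once.
\medskip

Section \ref{secbridge} collects the facts we need on bridges, with uniform constants. The Lyapunov condition is proved in Section \ref{seclyap} and is carried to the lattice in Section \ref{sectree}. Section \ref{secblock} treats one block of unit area, and Section \ref{secvol} treats arbitrary volumes. In Section \ref{sectop} we prove $(YM4)\Rightarrow(YM1)$.

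\section{Brownian bridges on the group.}\label{secbridge}

Put $\Theta(S)=\max q_S/\min q_S$. This function is finite and non-increasing, and $\Theta(S)-1$ decays exponentially as $S\to\infty$. In Sections \ref{secbridge} to \ref{secblock} we fix $0<T_0<T_1$ and take $T\in[T_0,T_1]$ and $g\in G$. The letter $C$ denotes constants that depend only on $G$, $T_0$ and $T_1$.

Let $\PP$ be the law of Brownian motion $(\gamma_s)_{s\leq T}$ started at the identity $1$. Let $\nu=\nu_g$ be the law of the bridge from $1$ to $g$, so that $\PP=\int\nu_g\,q_T(g)\,dg$. Under these measures $\gamma$ is a semimartingale on $[0,T]$, and we set
$$b_s=\int_0^s\circ d\gamma\,\gamma^{-1},\qquad \xi=b_T,\qquad b^\circ_s=b_s-\frac sT\,\xi .$$
The norm of $L^2([0,T],\g)$ is written $\|\cdot\|$.

We recall the Cameron--Martin formula on $G$, see \cite{MM,Gr91}. If $k$ is a deterministic path of finite energy with $k_0=1$, then
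$$b_s(k\gamma)=\int_0^s\Ad_{k}db+\int_0^s\dot kk^{-1}dr,$$
and for $\Psi\geq0$,
\begin{equation}\label{eqCM}
\begin{gathered}
q_T(k_Tg)\,\nu_{k_Tg}(\Psi)=q_T(g)\,\nu_g\big(\Psi(k\gamma)\,w_k\big),\\
w_k=\exp\Big(-\int_0^T\langle k^{-1}\dot k,db\rangle-\frac12\|k^{-1}\dot k\|^2\Big).
\end{gathered}
\end{equation}
An integration by parts in time defines $b(k\gamma)$ path by path, as an affine function of $b$. Taking $\Psi=1$ gives, for every deterministic $u$,
\begin{equation}\label{eqsubg}
\nu\Big(\exp\int_0^T\langle u,db\rangle\Big)\leq\Theta(T_0)\,e^{\|u\|^2/2}.
\end{equation}

Let $\cS$ be the class of functions $\Phi=f(\gamma_{s_1},b_{s_1},\dots,\gamma_{s_r},b_{s_r},b)$. Here $f$ is $C^1$, its last variable lies in $L^2([0,T],\g)$, and $f$ and its differential grow at most exponentially. By \eqref{eqsubg}, these functions and their derivatives have all moments.

Let $H$ be the space of $\g$-valued paths $h$ with $h_0=0$, normed by $\|\dot h\|$. For $h\in H$ put $D_h\Phi=\frac{d}{d\varepsilon}\Phi(e^{\varepsilon h}\gamma)|_{\varepsilon=0}$. Then
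\begin{equation}\label{eqDb}
D_hb_s=h_s+\int_0^s[h,db],\qquad\text{so that}\quad |D_h\xi|\leq C\|b\|\,\|\dot h\|\ \text{ if }h_T=0.
\end{equation}
Differentiating \eqref{eqCM} gives, for piecewise smooth $h$ with $h_T=0$,
\begin{equation}\label{eqibp}
\nu(D_h\Phi)=\nu\Big(\Phi\int_0^T\langle\dot h,db\rangle\Big).
\end{equation}
Write $|D\Phi|_H$ for the supremum of $D_h\Phi$ over the unit ball of $H$. For an interval $J\subset[0,T]$, write $|D\Phi|_J$ for the same supremum restricted to those $h$ that vanish outside the interior of $J$. We set
$$\cE_J(\Phi)=\nu\big(|D\Phi|_J^2\big),\qquad\cE=\cE_{[0,T]}.$$

Under $\PP$, the quantity $|D\Phi|_H$ is the norm of the Malliavin gradient of $\Phi$ with respect to the Brownian motion $\int\gamma^{-1}\circ d\gamma$. The Gaussian logarithmic Sobolev inequality and the Gaussian $L^{3/2}$ Poincar\'e inequality \cite{BGL,Pi} therefore read
\begin{equation}\label{eqgauss}
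\Ent_\PP(\Phi^2)\leq2\,\PP\big(|D\Phi|_H^2\big),\qquad
\|\Phi-\PP(\Phi)\|_{L^{3/2}(\PP)}\leq C\,\big\||D\Phi|_H\big\|_{L^{3/2}(\PP)}.
\end{equation}

We begin with the modes of $b$ that have mean zero. They behave as Gaussian variables.

\begin{lemma}\label{lemmodes}
Let $\phi$ be a piecewise smooth real function that vanishes outside the interior of $J$, with $\int\dot\phi^2=1$. Put $Z_\phi=\int\dot\phi\,db$. For $\Phi\in\cS$,
$$\nu\big(|Z_\phi|^2\Phi^2\big)\leq2d\,\nu(\Phi^2)+4\,\cE_J(\Phi),\qquad
\nu\big(\|b^\circ\|^2\Phi^2\big)\leq C\big(\nu(\Phi^2)+\cE(\Phi)\big).$$
\end{lemma}

\begin{proof}
Let $X\in\g$ be a unit vector, $h=\phi X$ and $x=\langle X,Z_\phi\rangle$. Since $\langle X,[X,\cdot]\rangle=0$, \eqref{eqDb} gives $D_hx=1$. Applying \eqref{eqibp} to $x\Phi^2$,
$$\nu(x^2\Phi^2)=\nu(\Phi^2)+2\nu(x\Phi D_h\Phi)\leq\nu(\Phi^2)+\tfrac12\nu(x^2\Phi^2)+2\nu\big((D_h\Phi)^2\big).$$
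Summing over an orthonormal basis of $\g$ proves the first bound. For the second, expand $b^\circ$ in a sine series. This gives $\|b^\circ\|^2=\sum_{j\geq1}(T/\pi j)^2|Z_{\phi_j}|^2$ with $\dot\phi_j=\sqrt{2/T}\cos(\pi js/T)$.
\end{proof}

The next two proofs retract free paths onto bridges. Let $z\mapsto k^z$ be a smooth family of smooth paths from $1$ to $z$, defined near a compact subset of $G$. We always choose it on $[0,1]$ and rescale time. For a free path $\gamma$, put
\begin{equation}\label{eqretract}
z=\gamma_Tg^{-1},\qquad\gamma'=(k^z)^{-1}\gamma .
\end{equation}
Then $\gamma'$ ends at $g$. When $\gamma$ moves in the direction $h\in H$, the point $z$ moves with speed $|h_T|$. The path $\gamma'$ moves in the direction $h'=\Ad_{k^{-1}}(h-\partial_\varepsilon k\,k^{-1})$, where $k=k^z$. This direction satisfies $h'_T=0$ and $\|\dot h'\|\leq C\|\dot h\|$.

The following inequality, and the idea of its proof, are due to Gross \cite{Gr91}. We include the argument because we need uniformity in $T$ and $g$.

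\begin{proposition}\label{propgross}
For $\Phi\in\cS$, $\ \Ent_\nu(\Phi^2)\leq C\,\cE(\Phi)+C\,\nu\big((1+|\xi|^2)\Phi^2\big)$.
\end{proposition}

\begin{proof}
Assume $\nu(\Phi^2)=1$. Fix a smooth $\psi$ on $G$, supported in a small ball around $1$, with $\int\psi^2dz=1$. For $z=e^\zeta$ in this ball take $k^z_s=e^{s\zeta/T}$. Then $w_{k^z}=w(z,\xi)$, where
$$w(z,\xi)=\exp\big(-\langle\zeta,\xi\rangle/T-|\zeta|^2/2T\big).$$
With the notation \eqref{eqretract}, define
$$\tilde\Phi(\gamma)=\psi(z)\,\Phi(\gamma')\,\big[q_T(g)\,w(z,\xi(\gamma'))\big]^{-1/2}.$$
This function belongs to $\cS$. By \eqref{eqCM}, the law of $(\gamma',z)$ under $\PP$ is $q_T(g)\,w\,d\nu\,dz$ for $z$ in the ball. Its law under $\tilde\Phi^2\PP$ is thus $\Phi^2\nu\otimes\psi^2dz$. Hence
$$\Ent_\PP(\tilde\Phi^2)\geq\Ent_\nu(\Phi^2)-C\,\nu\big((1+|\xi|)\Phi^2\big).$$
By \eqref{eqDb} and the bound on $h'$,
$$|D\tilde\Phi|_H^2\leq C\,\frac{\psi^2+|\nabla\psi|^2}{q_T(g)\,w}\,\Big(|D\Phi|^2_{[0,T]}+(1+|\xi|^2+\|b\|^2)\Phi^2\Big)(\gamma').$$
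Integrate this bound and use \eqref{eqgauss}. Finally, $\|b\|^2\leq C|\xi|^2+2\|b^\circ\|^2$, and Lemma \ref{lemmodes} removes the term in $b^\circ$.
\end{proof}

Topology enters through the next statement. It is a quantitative form of Gross's ergodicity theorem \cite{Gr93}; compare the weak spectral gap property of \cite{A98}.

\begin{proposition}\label{propweak}
Assume that $G$ is simply connected. For every smooth function $\Phi$ of finitely many values of $\gamma$, $\ \inf_{c\in\mathbb R}\nu(|\Phi-c|)\leq C\,\cE(\Phi)^{1/2}$.
\end{proposition}

\begin{proof}
Let $k$ be a path from $1$ to $z$ with energy at most $C$. By \eqref{eqsubg}, $w_k$ and $1/w_k$ have bounded moments under $\nu$. So \eqref{eqCM} and H\"older's inequality give
\begin{equation}\label{eqholder}
C^{-1}\|\Psi\|_{L^1(\nu)}\leq\|\Psi(k^{-1}\cdot)\|_{L^{3/2}(\nu_{zg})}\leq C\|\Psi\|_{L^2(\nu)}.
\end{equation}
Take a finite smooth partition of unity $(\theta_\alpha)$ on $G$, with a family $k^{\alpha,z}$ as above near the support of each $\theta_\alpha$. Put
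$$\Phi_\alpha(\gamma)=\Phi\big((k^{\alpha,z})^{-1}\gamma\big),\qquad\tilde\Phi=\sum_\alpha\theta_\alpha(z)\Phi_\alpha,\qquad z=\gamma_Tg^{-1}.$$
By \eqref{eqholder}, the norm of $|D\Phi_\alpha|_H$ in $L^{3/2}(\nu_{zg})$ is at most $C\cE(\Phi)^{1/2}$.

Let $z$ lie in the supports of both $\theta_\alpha$ and $\theta_{\alpha'}$. The loop $(k^{\alpha,z})^{-1}k^{\alpha',z}$ is contractible and depends smoothly on $z$. A smooth contraction for one value of $z$ yields one for all nearby values, by first moving $z$. By compactness, $k^{\alpha,z}$ and $k^{\alpha',z}$ are therefore joined by a piecewise smooth homotopy $(k^r)_{r\in[0,1]}$ with fixed endpoints, such that $k^r$ and $(k^r)^{-1}\partial_rk^r$ have energy at most $C$. Differentiating along the homotopy and using \eqref{eqholder},
\begin{equation}\label{eqglue}
\|\Phi_\alpha-\Phi_{\alpha'}\|_{L^{3/2}(\nu_{zg})}\leq C\,\cE(\Phi)^{1/2}.
\end{equation}

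Since $\sum_\alpha\nabla\theta_\alpha=0$, these two bounds show that $|D\tilde\Phi|_H$ has norm at most $C\cE(\Phi)^{1/2}$ in $L^{3/2}(\PP)$. Let $c=\PP(\tilde\Phi)$. By \eqref{eqgauss}, there is a point $z$ such that $\|\tilde\Phi-c\|_{L^{3/2}(\nu_{zg})}\leq C\cE(\Phi)^{1/2}$. Choose $\alpha$ with $\theta_\alpha(z)>0$. By \eqref{eqglue} the same bound holds for $\Phi_\alpha-c$, and the first inequality in \eqref{eqholder} ends the proof.
\end{proof}

\section{The Lyapunov condition.}\label{seclyap}

Lemma \ref{lemmodes} says nothing about $\xi$, which is the variable that appears in Proposition \ref{propgross}. We reach $\xi$ through the derivative of one mode in the direction of another. The argument resembles the commutator bound by which a magnetic Laplacian dominates its field strength \cite{AHS}. It requires $\g$ to be semisimple, which is the case when $G$ is compact and simply connected.

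\begin{theorem}\label{thmlyap}
Assume that $\g$ is semisimple. Let $J_1,\dots,J_M$ be subintervals of $[0,T]$ with disjoint interiors and total length at least $T/16$. For all $\kappa\geq1$ and $\Phi\in\cS$,
$$\nu\big(|\xi|\,\Phi^2\big)\leq C\Big((M+\kappa)\,\nu(\Phi^2)+\frac1\kappa\,\cE(\Phi)+\sum_{j=1}^M\cE_{J_j}(\Phi)\Big).$$
\end{theorem}

\begin{proof}
We first work on one interval $J=[s_0,s_0+\tau]$. Put $\omega(s)=2\pi(s-s_0)/\tau$. On $J$ define
$$\phi_1=\frac{\sqrt{2\tau}}{2\pi}\sin\omega,\qquad\phi_2=\frac{\sqrt{2\tau}}{2\pi}(1-\cos\omega),\qquad v_J=\phi_1\dot\phi_2=\frac1\pi\sin^2\omega,$$
and extend these functions by $0$. The functions $\dot\phi_1$ and $\dot\phi_2$ are orthonormal, and $\phi_1=\frac\tau{2\pi}\dot\phi_2$.

Write $Z_1=Z_{\phi_1}$, $Z_2=Z_{\phi_2}$ and $\eta_J=\int v_J\,db$. Let $(X_i)$ be an orthonormal basis of $\g$, and put $D_i=D_{\phi_1X_i}$. By \eqref{eqDb},
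\begin{equation}\label{eqcomm}
D_iZ_2=[X_i,\eta_J],\qquad D_i\xi=\frac\tau{2\pi}[X_i,Z_2].
\end{equation}

The Casimir operator $K=-\sum_i\mathrm{ad}_{X_i}^2$ is positive definite, because $\g$ is semisimple. Put
$$u=\frac{\xi}{\sqrt{1+|\xi|^2}},\qquad A_i=[X_i,K^{-1}u].$$
By \eqref{eqcomm},
$$|A_i|\leq C,\qquad|D_iA_i|\leq C|Z_2|,\qquad\sum_i\langle A_i,D_iZ_2\rangle=\langle u,\eta_J\rangle .$$
Apply \eqref{eqibp} to $\Phi^2\langle A_i,Z_2\rangle$ in the direction $\phi_1X_i$, and sum over $i$. This gives
\begin{align*}
\nu\big(\langle u,\eta_J\rangle\Phi^2\big)
&=\sum_i\nu\Big(\Phi^2\langle A_i,Z_2\rangle\langle X_i,Z_1\rangle-2\Phi\,D_i\Phi\,\langle A_i,Z_2\rangle-\Phi^2\langle D_iA_i,Z_2\rangle\Big)\\
&\leq C\,\nu\big((|Z_1|^2+|Z_2|^2)\Phi^2\big)+C\,\cE_J(\Phi)\\
&\leq C\big(\nu(\Phi^2)+\cE_J(\Phi)\big).
\end{align*}
The last step is Lemma \ref{lemmodes}. The constant does not depend on $\tau$.

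Now let $v=\sum_jv_{J_j}$, and let $\bar v$ be its mean on $[0,T]$. We have $\bar v\geq1/(32\pi)$ and
$$\sum_j\eta_{J_j}=\bar v\,\xi+Z,\qquad Z=\int_0^T(v-\bar v)\,db .$$
The function $v-\bar v$ is bounded and has mean zero. Lemma \ref{lemmodes} and the inequality $|Z|\leq\kappa+|Z|^2/\kappa$ therefore give
$$\nu(|Z|\Phi^2)\leq C\big(\kappa\,\nu(\Phi^2)+\cE(\Phi)/\kappa\big).$$
It remains to add the estimates for $J_1,\dots,J_M$, and to use $|u|\leq1$ and $\langle u,\xi\rangle\geq|\xi|-1$.
\end{proof}

\begin{remark}
In general one only has $\sum_j\cE_{J_j}\leq\cE$, and then the theorem controls $|\xi|$ and no more. The lattice form will dominate $\kappa\sum_j\cE_{J_j}$ with $M$ at most of order $\kappa$. On the set where $|\xi|$ is of order $\kappa$, this amounts to a control of $|\xi|^2$.
\end{remark}

\section{From the lattice to the bridge.}\label{sectree}

In this section $R$ is a rectangle with $N=mn$ plaquettes, and $T=Nt$. A gauge transformation attaches an element $\sigma_x\in G$ to each vertex and replaces $U_{xy}$ by $\sigma_xU_{xy}\sigma_y^{-1}$. It is an isometry in each edge variable. We call $F$ \emph{gauge invariant} if it is invariant under the transformations with $\sigma=1$ on the boundary. In that case each $|\nabla_eF|$ is gauge invariant too.

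We view $E(R)$ as the edge set of the dual graph, whose vertices are the plaquettes. Let $\cT$ be a spanning tree of this graph, rooted at a plaquette that has a boundary edge $e_0$. Number the plaquettes from $1$ to $N$ in depth-first order. Thus each plaquette precedes its descendants, and its children are explored clockwise, starting from the edge that leads to its parent (from $e_0$, for the root).

The coordinates below are the usual lasso variables \cite{Dr}. What we need is the identity for the gradients.

\begin{lemma}\label{lemcoord}
Let $F$ be smooth and gauge invariant. There are $g\in G$ and a smooth function $\Phi=f(\gamma_t,\gamma_{2t},\dots,\gamma_{(N-1)t})$ whose law under $\nu_g$ is the law of $F$ under $\mu$. Moreover there are $\g$-valued random variables $\Lambda_1,\dots,\Lambda_N$ such that
$$D_h\Phi=\sum_{j=1}^N\langle\Lambda_j,h_{jt}-h_{(j-1)t}\rangle\qquad\text{for all }h\in H,$$
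and such that $\nu_g(|\Lambda_j-\Lambda_l|^2)=\mu(|\nabla_eF|^2)$ whenever $e\in\cT$ joins the plaquettes $j$ and $l$.
\end{lemma}

\begin{proof}
A gauge transformation at the boundary vertices reduces us to the case where all boundary edges except $e_0$ carry $1$. These edges, together with $E(R)\setminus\cT$, form a spanning tree of the primal graph. So a unique gauge transformation at the interior vertices sets $U_e=1$ on $E(R)\setminus\cT$. In this gauge the remaining variables have density proportional to $\prod_pq_t(U_p)$ with respect to Haar measure.

Let $V_p$ be the variable on the edge between $p$ and its parent, oriented counterclockwise around $p$. For the root it is the frozen value $g$ on $e_0$. Let $c_1,\dots,c_r$ be the children of $p$ in clockwise order. The holonomy around $p$ is $Y_p=V_pV_{c_r}^{-1}\cdots V_{c_1}^{-1}$, that is,
$$V_p=Y_pV_{c_1}\cdots V_{c_r}.$$
Put $\gamma_{jt}=Y_1\cdots Y_j$. If the subtree of $p$ occupies the indices $[i,i']$, induction gives
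\begin{equation}\label{eqV}
V_p=\gamma_{(i-1)t}^{-1}\,\gamma_{i't}.
\end{equation}
In particular $\gamma_{Nt}=g$. The changes of variables from $V$ to $Y$ and from $Y$ to $\gamma$ are triangular and preserve Haar measure. Hence $(\gamma_{jt})$ has the law of the bridge at the times $jt$.

Let $f$ be $F$ written in these coordinates. Let $\nabla_if\in\g$ be its gradient for left multiplication of $\gamma_{it}$, and put $\Lambda_j=\sum_{i=j}^{N-1}\nabla_if$. The formula for $D_h\Phi$ follows by summation by parts.

Let $j$ be the parent of $l$, so that $j<l$. Multiply $\gamma_{it}$ on the left by $e^{\varepsilon X}$ for all $j\leq i<l$. The derivative of $f$ is then $\langle\Lambda_j-\Lambda_l,X\rangle$. By \eqref{eqV}, the variable $V_p$ changes only if the subtree of $p$ contains exactly one of $j$ and $l$, which means that $p=l$. The velocity of $V_l$ is an isometric image of $X$. Therefore $|\nabla_eF|=|\Lambda_j-\Lambda_l|$.
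\end{proof}

Let $Q$ be a set of consecutive indices, and let $J(Q)=\bigcup_{j\in Q}[(j-1)t,jt]$. If $h$ vanishes at the ends of $J(Q)$, we may subtract the same vector from all the $\Lambda_j$. Hence, for any $l\in Q$,
\begin{equation}\label{eqEJ}
\cE_{J(Q)}(\Phi)\leq t\sum_{j\in Q}\nu\big(|\Lambda_j-\Lambda_l|^2\big).
\end{equation}
Every spanning tree has bottlenecks. We place them where the energy of $F$ is small, so the tree will depend on $F$ and on the scale.

\begin{proposition}\label{proptree}
Let $L\geq4$ and $L\leq m,n\leq144L$, and assume that $T\in[T_0,T_1]$. Let $F$ be smooth and gauge invariant, and let $\kappa\geq1$. One can choose $\cT$, and $M\leq C\kappa$ intervals $J_j$ with disjoint interiors and total length at least $T/16$, so that
$$\cE(\Phi)\leq C\,\cD(F),\qquad\sum_{j=1}^M\cE_{J_j}(\Phi)\leq\frac C\kappa\,\cD(F).$$
\end{proposition}

\begin{proof}
Label the plaquettes by $(x,y)$, with $1\leq x\leq m$ and $1\leq y\leq n$. Let
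$$\ell=\max\big(1,\lfloor L/(4\sqrt\kappa)\rfloor\big),\qquad\text{so that}\quad\frac L{8\sqrt\kappa}\leq\ell\leq\frac L4 .$$
Given $x_0\leq m/2$ and $1\leq y_0\leq\ell$, let $\cT$ consist of
\begin{itemize}
\item the \emph{trunk}, made of the vertical dual edges of the column $x_0$;
\item the \emph{branches}, made of the horizontal dual edges of the rows $y\equiv y_0$ modulo $\ell$;
\item the \emph{twigs}, made of the vertical dual edges of the other columns, except those that enter a row $y_0+\ell,y_0+2\ell,\dots$ from below.
\end{itemize}
This is a spanning tree. We root it at $(x_0,1)$, with $e_0$ the bottom edge of that plaquette.

Let $S_{\rm tr}$ and $S_{\rm br}$ be the sums of $\mu(|\nabla_eF|^2)$ over the trunk and over the branches. By the pigeonhole principle we can choose $x_0$ and $y_0$ so that
$$S_{\rm tr}\leq3\,\cD(F)/m,\qquad S_{\rm br}\leq\cD(F)/\ell .$$

The path from a plaquette to the root has at most $\ell$ twig edges, $m$ branch edges and $n$ trunk edges. An edge of these three kinds is used by at most $\ell$, $2\ell m$ and $mn$ plaquettes respectively. By \eqref{eqEJ}, Lemma \ref{lemcoord} and the Cauchy--Schwarz inequality,
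$$\cE(\Phi)\leq3t\big(\ell^2\cD(F)+2\ell m^2S_{\rm br}+mn^2S_{\rm tr}\big)\leq3t(\ell^2+2m^2+3n^2)\,\cD(F)\leq C\,\cD(F).$$

Now consider an $\ell\times\ell$ square $Q\subset R$ that lies to the right of the trunk, and whose bottom row is a branch other than the lowest one. Each plaquette of that row has its parent to the west, so its twig, which points north, is explored before its eastern neighbour. The columns of $Q$ are thus listed one after the other, and $Q$ is a set of consecutive indices.

The right half of $R$ contains
$$M=\lfloor m/2\ell\rfloor\,\big(\lfloor n/\ell\rfloor-2\big)$$
disjoint squares of this kind. Since $\ell\leq\min(m,n)/4$, we have $N/(16\ell^2)\leq M\leq N/\ell^2\leq C\kappa$. We take the corresponding intervals $J(Q)$.

If $\ell=1$, then $\cE_{J(Q)}(\Phi)=0$ by \eqref{eqEJ}. Otherwise $t\ell^2\leq T/\kappa$. In that case, join each plaquette of $Q$ to the lower left corner of $Q$ inside the tree. Counting as before,
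$$\sum_Q\cE_{J(Q)}(\Phi)\leq2t\big(\ell^2\cD(F)+\ell^3S_{\rm br}\big)\leq4t\ell^2\,\cD(F)\leq\frac C\kappa\,\cD(F).\qedhere$$
\end{proof}

\section{The logarithmic Sobolev inequality on one block.}\label{secblock}

We can now follow the route of \cite[Section 3]{CG}.

\begin{theorem}\label{thmblock}
Assume that $G$ is simply connected, and let $R$ be as in Proposition \ref{proptree}. For every boundary condition and every smooth $F$, $\ \Ent_\mu(F^2)\leq C\,\cD(F)$.
\end{theorem}

\begin{proof}
\emph{Step 1: a super-Poincar\'e inequality.} Let $F$ be gauge invariant with $\mu(F^2)=1$, and let $\kappa\geq1$. Take the tree given by Proposition \ref{proptree}. Theorem \ref{thmlyap} yields
$$\nu(|\xi|\Phi^2)\leq C_1\big(\kappa+\cD(F)/\kappa\big),$$
where we may assume $C_1\geq1$. With $r=4C_1\kappa$, this gives
\begin{equation}\label{eqout}
\nu\big(\Phi^2\,\mathbf 1_{|\xi|>r}\big)\leq\frac14+\frac{\cD(F)}{4\kappa^2}.
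\end{equation}

Fix a smooth $\chi:\g\to[0,1]$, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$. Put $\Psi=\chi(\xi/r)\Phi$. By \eqref{eqDb},
$$|D\chi(\xi/r)|_{[0,T]}^2\leq Cr^{-2}\|b\|^2\,\mathbf 1_{|\xi|\leq2r}\leq C(1+\|b^\circ\|^2).$$
So $\cE(\Psi)\leq C(1+\cD(F))$ by Lemma \ref{lemmodes}. Proposition \ref{propgross} then gives
$$\Ent_\nu(\Psi^2)\leq C_2\big(\cD(F)+\kappa^2\big).$$
On the other hand, by Jensen's inequality and the bound $\log x\geq\lambda+1-e^\lambda/x$,
$$\Ent_\nu(\Psi^2)\geq\nu(\Psi^2)\log\frac{\nu(\Psi^2)}{\nu(|\Psi|)^2}\geq(\lambda+1)\,\nu(\Psi^2)-e^\lambda\,\nu(|\Psi|)^2 .$$
Choosing $\lambda=4C_2\kappa^2$, we obtain
$$\nu(\Psi^2)\leq\frac14+\frac{\cD(F)}{4\kappa^2}+e^{4C_2\kappa^2}\mu(|F|)^2 .$$
Add this to \eqref{eqout} and set $s=\kappa^{-2}$. By homogeneity,
\begin{equation}\label{eqsuper}
\mu(F^2)\leq s\,\cD(F)+e^{C_3/s}\,\mu(|F|)^2,\qquad0<s\leq1 .
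\end{equation}
The tree no longer appears in this inequality. By approximation, it holds for all Lipschitz gauge invariant $F$.
\smallskip

\emph{Step 2: tightening.} Apply \eqref{eqsuper} with $s=1$ to $F-c$. Propositions \ref{propweak} and \ref{proptree} then give $\Var_\mu(F)\leq C\cD(F)$ for gauge invariant $F$.

Next, \eqref{eqsuper} implies a defective logarithmic Sobolev inequality \cite{Wa}. We recall why, to show that the constants are uniform. Let $\mu(F^2)=1$ and $F_j=\min((|F|-2^j)_+,2^j)$. Then $\mu(F_j)^2\leq4^{-j}\mu(F_j^2)$. Choose $j_0\geq\max(1,C_3/\log2)$. For $j\geq j_0$, inequality \eqref{eqsuper} with $s=C_3/(j\log2)$ gives
$$j\,4^j\,\mu\big(|F|\geq2^{j+1}\big)\leq j\,\mu(F_j^2)\leq C\,\cD(F_j).$$
Since $\sum_j\cD(F_j)\leq\cD(F)$, summation gives $\Ent_\mu(F^2)\leq C\cD(F)+C\mu(F^2)$. Rothaus's lemma \cite{BGL} states that
$$\Ent_\mu(F^2)\leq\Ent_\mu\big((F-\mu(F))^2\big)+2\Var_\mu(F).$$
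This proves the theorem for gauge invariant functions.
\smallskip

\emph{Step 3: general functions.} We may assume $F>0$. Let $\bar F^2(U)=\int F^2(U^\sigma)\,d\sigma$ be the average of $F^2$ over the gauge transformations at the interior vertices. Then
$$\Ent_\mu(F^2)=\mu\big[\Ent_{d\sigma}\big(F^2(U^\sigma)\big)\big]+\Ent_\mu(\bar F^2).$$
Haar measure on $G$ satisfies a logarithmic Sobolev inequality, and this inequality tensorizes. Each vertex meets four edges and each edge has two ends, so the first term is at most $C\cD(F)$. For the second, $\bar F$ is gauge invariant and $\cD(\bar F)\leq\cD(F)$ by the Cauchy--Schwarz inequality.
\end{proof}

\section{Large volumes.}\label{secvol}

We pass to large domains by the recursive two-block method, see \cite{Ce}. The mixing estimate it needs is Migdal's formula \cite{Mi}. Integrating $\prod_pq_t(U_p)$ over the interior edges of a rectangle of area $S$ gives $q_S(U_\partial)$, where $U_\partial$ is the boundary holonomy and each plaquette has area $t$. For an annulus, one cuts along a path and integrates over that path last. In both cases,
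\begin{equation}\label{eqmigdal}
\text{the integral lies between }\min q_S\text{ and }\max q_S.
\end{equation}

\begin{lemma}\label{lemtwo}
Let $U'$ and $U''$ be random variables under a probability measure $\mu$. Assume that their joint law has a density $\varrho$ with respect to some product probability measure, with $\sup\varrho\leq\Theta\inf\varrho$. Then for $f\geq0$,
$$\Ent_\mu(f)\leq\Theta\,\big(\mu[\Ent_\mu(f\,|\,U')]+\mu[\Ent_\mu(f\,|\,U'')]\big).$$
\end{lemma}

\begin{proof}
If $U'$ and $U''$ are independent, the claim with constant $1$ is the superadditivity of relative entropy. This applies to the measure $\varrho^{-1}\mu$. Each of the three terms is an infimum of $\mu(f\log(f/c)-f+c)$, where the positive function $c$ is constant, depends on $U'$, or depends on $U''$. The integrand is nonnegative, so each term is monotone in the measure, and the lemma follows. This is the argument of Holley and Stroock.
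\end{proof}

\begin{proof}[Proof of $(YM1)\Rightarrow(YM2)$]
Constants now depend on $G$ and $a$. Let $L=\lceil\max(4,a/\sqrt t)\rceil$, so that $tL^2\geq a^2$. Let $c(m,n)$ be the best logarithmic Sobolev constant for an $m\times n$ rectangle that is valid for all boundary conditions. We show first that $c(m,n)\leq C$ for all $m,n\geq L$.

Suppose that $m,n\leq144L$. If $t\leq1$, then $tmn$ lies between $a^2$ and $144^2(a+5)^2$, and Theorem \ref{thmblock} applies. If $t>1$, the number of plaquettes is bounded and $\Theta(t)\leq\Theta(1)$. Then $\mu$ is a bounded perturbation of Haar measure, and the Holley--Stroock lemma applies.

Suppose next that $m>144L$ and $n\geq L$. Put $u=\lfloor\sqrt{m/L}\rfloor\geq12$. The middle third of $R=[0,m]\times[0,n]$ contains at least $u/6$ strips $[x_1,x_2]\times[0,n]$ of width $uL$ with disjoint interiors. Each strip has area at least $a^2u$.

Fix one strip, and let $R_1=[0,x_2]\times[0,n]$ and $R_2=[x_1,m]\times[0,n]$. Let $U'$ and $U''$ be the free variables outside $E(R_1)$ and outside $E(R_2)$. The remaining free edges are the interior edges of the strip. By \eqref{eqmigdal}, Lemma \ref{lemtwo} applies with $\Theta=\Theta(a^2u)\leq1+C/u$. The two conditional measures are Yang--Mills measures on $R_1$ and $R_2$. Hence
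$$\Ent_\mu(F^2)\leq\Big(1+\frac Cu\Big)\max_{m/3\leq m'\leq2m/3}c(m',n)\ \Big(\cD(F)+\sum_{e\in E(R_1)\cap E(R_2)}\mu\big(|\nabla_eF|^2\big)\Big).$$
Averaging over the strips gives
$$c(m,n)\leq\big(1+C\sqrt{L/m}\big)\max_{m/3\leq m'\leq2m/3}c(m',n).$$
Under iteration the widths decrease geometrically and stay above $L$, so the product of these factors is bounded. We reduce $m$ in this way, and then $n$. This proves the claim for rectangles.

Finally let $R$ be an $a$-large torus. Cover $\mathbb Z/m\mathbb Z$ by two arcs, with lengths between $m/2$ and $m-1$, that overlap in two arcs of length at least $m/8$. This covers $R$ by two cylinders that overlap in two annuli. Cover each cylinder in the same way by two rectangles. All the overlaps have area at least $a^2/16$. By \eqref{eqmigdal} and Lemma \ref{lemtwo}, each of these two steps costs a factor at most $2\,\Theta(a^2/16)^2$. The rectangles obtained have sides at least $\max(4,a/(2\sqrt t))$, so the previous case applies with $a/2$ in place of $a$.
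\end{proof}

\begin{corollary}
Let $G$ be simply connected.
\begin{itemize}
\item[1)] For each $t>0$ there is a unique Gibbs measure on $\mathbb Z^2$. It satisfies $\Ent(F^2)\leq C_{LS}\cD(F)$ for all smooth local $F$, with $C_{LS}$ independent of $t$.
\item[2)] On an $a$-large domain, let $T_A$ be the hitting time of a closed set $A$ by the stationary dynamics. The probability that $T_A>s$ is at most $\exp(-\mu(A)s/C_P)$.
\end{itemize}
\end{corollary}

\begin{proof}
Fix a square $R_0$, and let $R$ increase to $\mathbb Z^2$. Apply \eqref{eqmigdal} to the annulus between them. The marginal of $\mu$ on the edges of $R_0$ converges, uniformly in the boundary condition, to the measure with density $\prod_{p\subset R_0}q_t(U_p)$. This gives existence and uniqueness, and $(YM2)$ passes to the limit.

For 2), a function $f$ that vanishes on $A$ satisfies $\mu(A)\mu(f^2)\leq\Var_\mu(f)\leq C_P\cD(f)$. So the killed semigroup decays in $L^2(\mu)$ at rate at least $\mu(A)/C_P$.
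\end{proof}

\begin{remark}
The order of the gap is optimal, even among gauge invariant functions. On $\mathbb Z^2$, let $L=\lceil t^{-1/2}\rceil$ and let $\chi$ be a nonconstant smooth real central function. Let $F$ be the average over $L\leq j<2L$ of $\chi$ evaluated at the holonomy around $[-j,j]^2$. These loops have no edge in common, so $\cD(F)$ is bounded. The conjugacy classes of their holonomies are distributed as those of a Brownian motion at the times $4tj^2$. As $t\to0$, the variance of $F$ therefore tends to the variance of $\int_1^2\chi(\gamma_{4u^2})\,du$, which is positive.
\end{remark}

\section{Groups that are not simply connected.}\label{sectop}

The remaining implication is a rigorous form of the freezing of topological charge that is familiar from simulations \cite{LS}.

\begin{proposition}
Assume that $\pi_1(G)\neq0$. Let $R$ be the square of side $\lceil a/\sqrt t\rceil$, with all boundary edges equal to $1$. For small $t$, the spectral gap of $\mathcal L$ is at most $Ce^{-c/t}$, where $c>0$ and $C$ depend only on $G$ and $a$. Hence $(YM4)\Rightarrow(YM1)$.
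\end{proposition}

\begin{proof}
Use the coordinates of Lemma \ref{lemcoord}, for any tree. Here $g=1$ and $T\in[a^2,4a^2]$. Let $2r$ be smaller than the injectivity radius. Let $\chi$ be a smooth radial function with values in $[0,1]$, equal to $1$ on the ball $B(1,r)$ and supported in $B(1,2r)$.

On the set where all the $Y_j$ lie in $B(1,2r)$, the homotopy class of the geodesic polygon through the points $\gamma_{jt}$ is locally constant. Therefore
$$F=\mathbf 1_{\{\text{the polygon is contractible}\}}\prod_p\chi(U_p)$$
is smooth, and $|\nabla_eF|\leq C$ for every $e$.

Let $B$ be the event that, for some $j$, the bridge leaves $B(\gamma_{jt},r)$ during $[jt,(j+1)t]$. On $[0,3T/4]$ the bridge has a bounded density with respect to $\PP$, and the same holds for the reversed bridge. So $\nu(B)\leq CNe^{-c/t}$. Outside $B$, the gradient of $F$ vanishes and $F$ is the indicator of the event that $\gamma$ is contractible. It follows that $\cD(F)\leq CN^2e^{-c/t}$.

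The probability that $\gamma$ is contractible is $\tilde q_T(1)/\sum_z\tilde q_T(z)$, where $\tilde q$ is the heat kernel of the universal cover and $z$ runs over the preimage of $1$. This ratio is continuous in $T$ and lies strictly between $0$ and $1$. So $\Var_\mu(F)$ is bounded below for small $t$. Since $N\leq4a^2/t$, the result follows.
\end{proof}

\begin{remark}
For simply connected $G$, $(YM4)$ shows that the stationary dynamics $(U(s))$ satisfies
$$\big|\mathrm{Cov}\big(F(U(0)),F'(U(s))\big)\big|\leq e^{-s/C_P}\sqrt{\Var_\mu(F)\Var_\mu(F')}.$$
For uniformly bounded observables this passes to any limit in law as $t\to0$. We have not identified a limiting Dirichlet form with that of the process of \cite{CCHS}. Our proof uses the semigroup property of $q_t$ throughout, so it does not cover the Wilson action. We have also not tracked the dependence of the constants on $G$.
\end{remark}

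\begin{thebibliography}{99}

\bibitem{A98} S. Aida. Uniform positivity improving property, Sobolev inequalities, and spectral gaps. \emph{J. Funct. Anal.} 158 (1998), 152--185.

\bibitem{A25} S. Aida. Asymptotics of lowlying Dirichlet eigenvalues of Witten Laplacians on domains in pinned path groups. arXiv:2512.09419.

\bibitem{AHS} J. Avron, I. Herbst and B. Simon. Schr\"odinger operators with magnetic fields. I. \emph{Duke Math. J.} 45 (1978), 847--883.

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{BB} R. Bauerschmidt and T. Bodineau. Log-Sobolev inequality for the continuum sine-Gordon model. \emph{Comm. Pure Appl. Math.} 74 (2021), 2064--2113.

\bibitem{BD} R. Bauerschmidt and B. Dagallier. Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. \emph{Comm. Pure Appl. Math.} 77 (2024), 2579--2612.

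\bibitem{CG} P. Cattiaux and A. Guillin. Hitting times, functional inequalities, Lyapunov conditions and uniform ergodicity. \emph{J. Funct. Anal.} 272 (2017), 2361--2391.

\bibitem{CGWW} P. Cattiaux, A. Guillin, F.-Y. Wang and L. Wu. Lyapunov conditions for super Poincar\'e inequalities. \emph{J. Funct. Anal.} 256 (2009), 1821--1841.

\bibitem{Ce} F. Cesi. Quasi-factorization of the entropy and logarithmic Sobolev inequalities for Gibbs random fields. \emph{Probab. Theory Related Fields} 120 (2001), 569--584.

\bibitem{CCHS} A. Chandra, I. Chevyrev, M. Hairer and H. Shen. Langevin dynamic for the 2D Yang--Mills measure. \emph{Publ. Math. IH\'ES} 136 (2022), 1--147.

\bibitem{CLW} X. Chen, X.-M. Li and B. Wu. A concrete estimate for the weak Poincar\'e inequality on loop space. arXiv:0910.4846.

\bibitem{CS} I. Chevyrev and H. Shen. Invariant measure and universality of the 2D Yang--Mills Langevin dynamic. arXiv:2302.12160.

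\bibitem{Dr} B. K. Driver. YM$_2$: continuum expectations, lattice convergence, and lassos. \emph{Comm. Math. Phys.} 123 (1989), 575--616.

\bibitem{Eb} A. Eberle. Absence of spectral gaps on a class of loop spaces. \emph{J. Math. Pures Appl.} 81 (2002), 915--955.

\bibitem{Gr91} L. Gross. Logarithmic Sobolev inequalities on loop groups. \emph{J. Funct. Anal.} 102 (1991), 268--313.

\bibitem{Gr93} L. Gross. Uniqueness of ground states for Schr\"odinger operators over loop groups. \emph{J. Funct. Anal.} 112 (1993), 373--441.

\bibitem{Le} T. L\'evy. Yang--Mills measure on compact surfaces. \emph{Mem. Amer. Math. Soc.} 166 (2003), no. 790.

\bibitem{LS} M. L\"uscher and S. Schaefer. Lattice QCD without topology barriers. \emph{J. High Energy Phys.} 07 (2011), 036.

\bibitem{MM} M.-P. Malliavin and P. Malliavin. Integration on loop groups. I. Quasi invariant measures. \emph{J. Funct. Anal.} 93 (1990), 207--237.

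\bibitem{Mi} A. A. Migdal. Recursion equations in gauge field theories. \emph{Sov. Phys. JETP} 42 (1975), 413--418.

\bibitem{Pi} G. Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer, 1986, 167--241.

\bibitem{SZZ} H. Shen, R. Zhu and X. Zhu. A stochastic analysis approach to lattice Yang--Mills at strong coupling. \emph{Comm. Math. Phys.} 400 (2023), 805--851.

\bibitem{SZ} D. W. Stroock and B. Zegarli\'nski. The equivalence of the logarithmic Sobolev inequality and the Dobrushin--Shlosman mixing condition. \emph{Comm. Math. Phys.} 144 (1992), 303--323.

\bibitem{Wa} F.-Y. Wang. Functional inequalities for empty essential spectrum. \emph{J. Funct. Anal.} 170 (2000), 219--245.

\end{thebibliography}

\end{document}
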